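\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}

\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\CC{\mathbb C}
\def\PP{\mathbb P}
\def\ZZ{\mathbb Z}
\def\Gr{{\rm Gr}}
\def\fm{{\mathfrak m}}

\newtheorem*{theo}{Theorem}
\newtheorem*{coro}{Corollary}
\newtheorem{lemm}{Lemma}

\begin{document}

\title{Generic singularities of affine Schubert varieties of type ADE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the generic singularities of all Schubert varieties in the affine
flag varieties of types A, D and E. Such a singularity is Kleinian of type A,
or is the cone over a Milnor hypersurface, over an adjoint variety, or over a
product of minuscule varieties from an explicit list. All of them occur.
\end{abstract}
\maketitle

\section{Introduction}

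Let $G$ be a simple, simply connected complex group of type A, D or E, and let
$\cF=G(\CC((t)))/\cB$ be its affine flag variety, where $\cB$ is an Iwahori
subgroup. Each element $w$ of the affine Weyl group defines a cell
$\Omega_w=\cB w\cB/\cB$ of dimension $l(w)$, whose closure $X_w$ is a normal
projective variety. Up to smooth fibrations, the $X_w$ include the Schubert
varieties of all the partial flag varieties attached to $G$, finite or affine.

We determine the singularity of $X_w$ along each irreducible component of its
singular locus. For the finite flag variety of $SL_n$, whose singular components
were found in \cite{bw,co,klr,m1}, this is a theorem of Manivel \cite{m2} and
Cortez \cite{co}: one meets only cones of rank one matrices and quadratic cones.
Brion and Polo \cite{bp} had obtained cones over highest weight orbits, under
hypotheses that hold in minuscule and cominuscule flag varieties. In the affine
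Grassmannian, Malkin, Ostrik and Vybornov \cite{mov} treated the Schubert
varieties stable under $G(\CC[[t]])$; for simply-laced $G$ they found Kleinian
singularities of type A and minimal nilpotent orbit closures. Here $w$ is
arbitrary, and no list of the components is needed. We rely instead on
torus-stable curves and surfaces, an approach to singular loci that goes back to
Peterson and to Carrell and Kuttler \cite{ck}.

The statement involves two families of varieties. For $1\le a\le b$, the
{\em Milnor hypersurface} $H_{a,b}\subset\PP^a\times\PP^b$ is defined by
$x_0y_0+\cdots+x_ay_a=0$. A {\em minuscule variety} is the closed orbit in
$\PP(V_\lambda)$, for a minuscule weight $\lambda$ of a simple simply-laced group.
Its {\em norm} is $(\lambda,\lambda)$, the roots having norm $2$. The minuscule
varieties are the Grassmannians, the even quadrics, the spinor varieties $S_r$ of
type $D_r$, and two exceptional ones:
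$$\begin{array}{c|ccccc}
 &\Gr(k,r)&Q^{2k}&S_r&E_6/P_1&E_7/P_7\\ \hline
{\rm norm}&k(r-k)/r&1&r/4&4/3&3/2
\end{array}$$
Products are always taken in their Segre embedding.

\begin{theo}
Let $X_v$ be an irreducible component of the singular locus of $X_w\subset\cF$.
Then $X_w$ is covered along $\Omega_v$ by affine open sets isomorphic to
$\Omega_v\times N$, where $N$ is one of the following:
\begin{enumerate}
\item the surface $xy=z^m$, with $m\ge2$;
\item the cone over a Milnor hypersurface $H_{a,b}$, with $b\ge2$;
\item the closure of the minimal nilpotent orbit of a simple Lie algebra of type
D or E;
\item the cone over a product $Y$ of minuscule varieties whose norms add up to at
most $2$, with $Y$ not a projective space.
\end{enumerate}
Conversely, each of these varieties occurs for some $G$, $v$ and $w$.
\end{theo}

Explicitly, with $Q^2=\PP^1\times\PP^1$, the varieties $Y$ in (4) are:
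\begin{itemize}
\item $\PP^a\times\PP^b$, $Q^{2k}$, $\PP^a\times Q^{2k}$, $Q^{2k}\times Q^{2l}$,
and $\Gr(2,r)$ for $r\ge5$;
\item $\PP^a\times\PP^b\times\PP^c$ with
$\frac1{a+1}+\frac1{b+1}+\frac1{c+1}\ge1$;
\item $\Gr(3,r)$ for $6\le r\le9$, $\Gr(4,8)$, $S_r$ for $5\le r\le8$, $E_6/P_1$
and $E_7/P_7$;
\item $\PP^a\times\Gr(2,5)$ for $a\le4$, $\PP^a\times S_5$ for $a\le3$,
$\PP^a\times\Gr(2,6)$ and $\PP^a\times E_6/P_1$ for $a\le2$;
\item the product of $\PP^1$ with $\Gr(2,7)$, $\Gr(2,8)$, $\Gr(3,6)$, $S_6$ or
$E_7/P_7$.
\end{itemize}
The theorem of \cite{m2} involves the first two entries, and \cite{mov} the cases
(1), (3), and (2) with $a=b$.

The local intersection cohomology of the cone over a smooth projective variety is
the primitive cohomology of that variety. By \cite{kl}, and the computation for
minimal orbits recalled in \cite{mov}, we get:

\begin{coro}
In the four cases of the theorem, the Kazhdan--Lusztig polynomial $P_{v,w}(q)$ is
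\begin{enumerate}
\item $1$;
\item $1+q+\cdots+q^{\min(a,b-1)}$;
\item $\sum_iq^{e_i-1}$, where the $e_i$ are the exponents of the Lie algebra;
\item $\sum_{2i\le\dim Y}\big(b_{2i}(Y)-b_{2i-2}(Y)\big)q^i$.
\end{enumerate}
\end{coro}

The theorem does not extend to simply-laced Kac--Moody groups of indefinite type.
We show at the end that a single such flag variety can have infinitely many
generic singularities of dimension three, whereas the list above contains two.
In the non-simply-laced affine types further singularities appear \cite{mov}, and
we do not classify them.

\section{Proof of the theorem}

\noindent{\em The transversal}.
Let $T_0$ be the maximal torus of $G$ and $\Phi$ its root system, with
$(\alpha,\alpha)=2$. We identify roots with coroots. Let $T=T_0\times\CC^*$ include
the loop rotations. An affine root is a character $\rho=\bar\rho+k\delta$ of $T$,
with $\bar\rho\in\Phi$ if $\rho$ is real and $\bar\rho=0$ otherwise, and
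$(\rho,\rho')$ means $(\bar\rho,\bar\rho')$. We also view affine roots as functions
on the apartment, with $\delta=1$. The positive ones are those positive on the
fundamental alcove $\mathbf a$.

The transversal $N=\cN_{v,w}=X_w\cap\cB^-v\cB/\cB$ is a normal irreducible affine
variety of dimension $l(w)-l(v)$, contracted to $v$ by a one-parameter subgroup of
$T$. The point $v$ has a neighbourhood isomorphic to $\Omega_v\times N$; see
\cite{kl,ku}. Our hypothesis means that $v$ is the only singular point of $N$. It
implies that {\em every left or right descent of $w$ is a descent of $v$}, since
for a descent $s$ of $w$ the singularities of $X_w$ at $v$ and at $sv$
(respectively $vs$) are the same.

Embed $N$ equivariantly in its Zariski tangent space $V$ at $v$, with $v$ at the
origin. After composing the action with inversion, the weights of $V$ are affine
roots that are positive on $\mathbf a$ and on $v\mathbf a$. A real weight $\rho$ has
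multiplicity one; we write $e_\rho$ for a weight vector and $x_\rho$ for the dual
coordinate. The line $\CC e_\beta$ lies in $N$ exactly when $\beta$ belongs to
$$E=\{\beta>0,\ v<s_\beta v\le w\}.$$
The space $V_\delta$ lies in ${\rm Lie}(T_0)\otimes t^{-1}$, and we put
$\eta_\beta=\bar\beta\otimes t^{-1}$.

Let $\Pi$ be a vector space spanned by real roots, $T_\Pi$ the subtorus on which it
vanishes, and $N^\Pi$ the reduced fixed locus of $T_\Pi$ in $N$. The component of
$\cF^{T_\Pi}$ through $v$ is the flag variety of the system of roots in $\Pi$, and
$X_w$ meets it in a union of Schubert varieties. So each irreducible component of
$N^\Pi$ is a transversal $\cN_{v',w'}$ for that system, where the inversions of $v'$
are those of $v$ that lie in $\Pi$. As $N^\Pi\setminus\{0\}$ is smooth, these
components are smooth and disjoint away from the origin.

\begin{lemm}\label{planes}
Let $\Pi$ be a plane and $S$ an irreducible component of $N^\Pi$.
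\begin{enumerate}
\item If $S$ is smooth, it is an affine space, with coordinates the $x_\beta$ such
that $\CC e_\beta\subset S$. This is always so when $\delta\notin\Pi$.
\item Suppose $\delta\in\Pi$, and let $\{\beta>0,\ \beta'>0\}$ be the narrowest strip
bounded by walls of $\Pi$ that contains $\mathbf a$ and $v\mathbf a$. Then
$\dim S\le2$ and $E\cap\Pi\subset\{\beta,\beta'\}$. In particular
$\beta\mapsto\bar\beta$ is injective on $E$.
\item If $S$ is singular, then $\beta+\beta'=m\delta$ with $m\ge2$, and $S$ is the
surface $x_\beta x_{\beta'}=x_\delta^m$, for a linear form $x_\delta$ of weight
$\delta$. Its tangent space is spanned by $e_\beta,e_{\beta'},\eta_\beta$. Moreover
$\delta-\beta$ is not a weight of $V$.
\end{enumerate}
\end{lemm}

\begin{proof}
A smooth $S$ is equivariantly isomorphic to its tangent space, whose weights are
real since $T_0$ has isolated fixed points in $\cF$. If $\delta\notin\Pi$, the root
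system is $A_1\times A_1$ or $A_2$, and all its Schubert varieties are smooth.

If $\delta\in\Pi$, the system is affine $A_1$. Write $S=\cN_{v',w'}$. When
$l(w')\ge3$, let $u$ be obtained from $w'$ by erasing its last two letters. Then
$\cN_{u,w'}$ is a slice in the affine Grassmannian of $PGL_2$, isomorphic to
$xy=z^m$ with $m=l(u)+1$ \cite[\S5.1]{mov}. Since $S$ is smooth away from the
origin, $v'<u$ is impossible, so $\dim S\le2$. If $S$ is singular, then $v'$ has the
descents of $w'$, so $v'=u$.

It follows that $E\cap\Pi$ can only contain the roots giving the two covers of $v'$.
These are $\beta$ and $\beta'$, and $\beta+\beta'=(l(v')+1)\delta$. In the singular
case $S$ is a toric surface whose two stable curves have weights $\beta,\beta'$, so
$z$ has weight $\delta$. In that weight, the tangent space of the flag variety of
$\Pi$ is $\CC\eta_\beta$. Finally, the real weights of $V$ in $\Pi$ are of the form
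$\beta+k\delta$ or $\beta'+k\delta$ with $k\ge0$, whereas
$\delta-\beta=\beta'-(m-1)\delta$.
\end{proof}

For distinct $\beta,\gamma\in E$, we write $\beta\sim\gamma$, and call them
{\em neighbours}, if their lines lie in a smooth component of
$N^{\langle\beta,\gamma\rangle}$. Let $R\subset E$ be the set of roots whose line lies
in a singular surface as in (3). Let $A(\beta)$ be the set of neighbours of $\beta$,
together with $\delta$ if $\beta\in R$. Decomposing $T_{e_\beta}N$ according to the
planes through $\beta$, we see that {\em $x_\beta$ and the $x_\gamma$,
$\gamma\in A(\beta)$, are local coordinates on $N$ at $e_\beta$}.

In particular, if $N$ is a surface, it is a component of some $N^\Pi$, and we are in
case (1) of the theorem. From now on $\dim N=n+1\ge3$, so $A(\beta)$ has $n\ge2$
elements.

\begin{lemm}\label{klein}
Let $\beta\in R$. Then $m=2$, and every $\gamma\sim\beta$ satisfies
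$(\beta,\gamma)=1$ and $\gamma-\beta+\delta\in E$.
\end{lemm}

\begin{proof}
Let $S$ be the singular surface through $e_\beta$. By Lemma \ref{planes}(1), the
lines of $\beta$ and $\gamma$ are the axes of a $T$-stable surface $P\simeq\CC^2$ in
$N$, with coordinates $x=x_\beta$ and $y=x_\gamma$. The sections of the tangent
bundle of $N$ over $P\setminus\{0\}$ are polynomial maps $P\to V$. They form a
reflexive, hence free, module over $\CC[x,y]$, with a basis of $T$-eigenvectors.

Exactly one basis vector $\theta$ has weight congruent to $\delta$ modulo $\beta$.
Along the $x$-axis it is tangent to $S$, so after scaling
$\theta(x,0)=x^a(\eta_\beta+O(x))$ with $a\ge0$. The coefficient of $x^iy^j$ in
$\theta$ then has weight $\delta+(i-a)\beta+j\gamma$.

If $a=0$, then $\theta(0,y)$ is tangent to $N^{\langle\gamma,\delta\rangle}$ and tends
to $\eta_\beta$ as $y\to0$. This forces $\eta_\beta\in\CC\eta_\gamma$, which is false
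since $\gamma\notin\langle\beta,\delta\rangle$. So $a\ge1$. As $\theta(0,1)\ne0$, some
$\delta-a\beta+j\gamma$ with $j\ge0$ is a weight of $V$. It is not $\delta-\beta$.
Computing its norm, we find $a=j=1$ and $(\beta,\gamma)=1$. Thus $A(\gamma)$ contains
a root congruent to $\delta-\beta$ modulo $\gamma$, and this can only be
$\gamma'=\gamma-\beta+\delta$.

The torus $T_{\langle\beta,\delta\rangle}$ fixes the connected set $S\setminus\{0\}$,
so its weights on the tangent spaces of $N$ at $e_\beta$ and at $e_{\beta'}$ agree.
Hence $\beta'$ has a neighbour congruent to $\gamma$ modulo
$\langle\beta,\delta\rangle$. Its product with $\beta'$ is $1$, so its finite part is
$\bar\gamma-\bar\beta$, and it equals $\gamma'$. The first part now shows that
$\gamma'-\beta'+\delta\in E$. This root has finite part $\bar\gamma$, so it equals
$\gamma$, whence $\beta+\beta'=2\delta$.
\end{proof}

\medskip\noindent{\em Blowing up}.
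Let $\widetilde N$ be the blow-up of $N$ at the origin, and $Y\subset\PP(V)$ its
exceptional divisor. We write $\beta$ for the point $[e_\beta]$ of $Y$.

\begin{lemm}\label{blow}
The varieties $\widetilde N$ and $Y$ are smooth and irreducible, and the $T_0$-fixed
points of $Y$ are the $\beta\in E$. The open set $x_\beta\ne0$ of $Y$ is an affine
space with coordinates $y_\gamma=x_\gamma/x_\beta$, $\gamma\in A(\beta)$. The
$T_0$-stable curves through $\beta$ are the lines joining it to its neighbours and,
if $\beta\in R$, a conic joining it to $\beta'$.
\end{lemm}

\begin{proof}
Fix $\beta\in E$, and complete our coordinates to a basis of eigenforms $x_\rho$ on
$V$, indexed by their weights. Put $h(\rho)=2-(\rho,\beta)\in\{0,\ldots,4\}$. Then
$h\ge1$ on $A(\beta)$. Near $e_\beta$, the section $N\cap\{x_\beta=1\}$ is a graph
$x_\rho=\sum_kc_{\rho,k}x^k$, the series being in the variables $x_\gamma$,
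$\gamma\in A(\beta)$, without constant term. If $c_{\rho,k}\ne0$, then
$\sum k_\gamma\gamma-\rho\in\ZZ\beta$, so $h(k)=\sum k_\gamma h(\gamma)$ has the
parity of $h(\rho)$.

On the blow-up of $V$, use the coordinates $s=x_\beta$ and $y_\rho=x_\rho/x_\beta$. If
$s=u^2\ne0$, the value at $u^{-1}$ of the cocharacter $\bar\beta$ moves the point
$(s,y)$ to the point $x_\beta=1$, $x_\rho=u^{h(\rho)}y_\rho$. This is close to
$e_\beta$ when $(s,y)$ is small. So near $\beta$, and for $s\ne0$, the equations of
$\widetilde N$ are
\begin{equation}\label{graph}
y_\rho=\sum_kc_{\rho,k}\,s^{(h(k)-h(\rho))/2}\,y^k.
\end{equation}

We claim that no exponent of $s$ is negative. A linear term $y_\gamma$ can be read on
the component of $N^{\langle\beta,\gamma\rangle}$ through $e_\beta$. There $x_\rho$ is
a polynomial in the generators given by Lemma \ref{planes}, so $\rho=\gamma+j\beta$
with $j\ge0$, and the exponent is $j$. For the other terms $h(k)\ge2$, so the exponent
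is at least $-1$, with equality only if $\bar\rho=-\bar\beta$.

Suppose that $-1$ occurs. Multiplying (\ref{graph}) by $s$, we get a holomorphic map
$\psi(s,(y_\gamma))$ with values in $N$, such that $x_\beta\circ\psi=s$ and
$x_\gamma\circ\psi=sy_\gamma$. For suitable $y$, the point $p=\psi(0,y)$ is nonzero,
and only involves weights with finite part $-\bar\beta$. It is a smooth point of $N$,
lying on a component $S$ of $N^{\langle\beta,\delta\rangle}$. The function $x_\beta$
vanishes at $p$, and its differential is nonzero on $T_pN$, hence on $T_pS$. So $S$ is
not a line. It is not a singular surface, since there
$x_\beta=x_\delta^2/x_{\beta'}$ vanishes to order two at $p$. So it is a plane with
coordinates $x_\beta,x_{\beta'}$, and $\beta'\in A(\beta)$. But then both coordinates
vanish at $p$, a contradiction.

Hence $\widetilde N$ is a graph near $\beta$, and $Y=\{s=0\}$ is smooth there. The
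weights $\bar\gamma-\bar\beta$, $\gamma\in A(\beta)$, of $T_0$ on $T_\beta Y$ are
nonzero. They are pairwise non-proportional, because no three roots are collinear and
$A(\beta)$ does not contain both $\delta$ and $\beta'$. So $Y$ has exactly $n$ stable
curves through $\beta$. By Lemmas \ref{planes} and \ref{klein} they are the lines and
the conic of the statement, and their fixed points belong to $E$.

Since $N$ is normal, $Y$ is connected. Any two fixed points therefore lie on a
connected curve, and even on a $T_0$-stable one, as we see by taking a limit in the
Chow variety. So all the fixed points are in $E$. A nonempty singular locus would
contain a fixed point, so $Y$ is smooth, and so is $\widetilde N$. Finally, the open
set $x_\beta\ne0$ of $Y$ is contracted to $\beta$ by the cocharacter $-\bar\beta$, so
the description of $Y$ as a graph extends to it.
\end{proof}

On this open set each $y_\rho$ is a polynomial $F_\rho$ in the $y_\gamma$. It is a
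$T$-eigenvector, and has degree $h(\rho)$ when $y_\gamma$ is given degree $h(\gamma)$.
We record two consequences.

\smallskip
(a) {\em If $\beta,\gamma\in E$ and $(\beta,\gamma)=1$, then $\beta\sim\gamma$.}
Indeed $F_\gamma$ is nonzero of degree one, so it is a variable.

\smallskip
(b) {\em Let $\beta\sim\gamma$, let $\ell$ be the line joining them, and
$\mu=\gamma-\beta$. There is a bijection $\rho\mapsto\rho+k_\rho\mu$ from
$A(\beta)\setminus\{\gamma\}$ to $A(\gamma)\setminus\{\beta\}$, with $k_\rho\ge0$, such
that $N_{\ell/Y}=\bigoplus_\rho\cO(1-k_\rho)$. For real $\rho$, we have $k_\rho=0$ if
and only if $\rho\sim\gamma$; and $k_\rho\ge2$ only if $k_\rho=2$ and
$\bar\rho=-\bar\mu$.}

To see this, split $N_{\ell/Y}$ equivariantly into line bundles, and compare their
weights at the two ends. Their degrees are at most one because $\ell$ is a line. If
$\rho\sim\gamma$ and $k_\rho>0$, then $\rho$ is the image of some $\rho-k\mu$ with
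$k>0$, and $\bar\rho$ lies strictly between two points of $\Phi\cup\{0\}$, which is
absurd. The last assertion follows by computing norms. We call $\rho+k_\rho\mu$ the
{\em partner} of $\rho$.

\smallskip
We now identify $Y$, according to whether it contains a stable conic or not.

\medskip\noindent{\em First case}: $R=\emptyset$.
Call $(p_0,p_1,p_2)$ a {\em bad triple} if $p_0\sim p_1\sim p_2$,
$p_0\not\sim p_2$ and $\bar p_1=\bar p_0+\bar p_2$. By (b), a stable line whose normal
bundle has a negative summand produces a bad triple.

\begin{lemm}\label{bad}
There is no bad triple.
\end{lemm}

\begin{proof}
Given a bad triple, the partner of $p_0$ along the line $p_1p_2$ is neither $p_0$ nor
imaginary, so it is $p_3=p_0+2(p_2-p_1)$. Then $p_3\not\sim p_1$, since otherwise
$p_3$ would also be its own partner. So $(p_1,p_2,p_3)$ is bad. Continuing, we obtain
roots $p_i\in E$, $i\in\ZZ/6$, whose finite parts form a system $A_2$, with
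$p_{i+3}=p_i+2(p_{i+2}-p_{i+1})$. This relation says that
$p_{i-1}+p_{i+1}-p_i=e\delta$ for an integer $e$ independent of $i$. The real roots
$q_i=p_i-e\delta$ satisfy $q_{i+3}=-q_i$ and $q_0+q_2+q_4=0$.

By Lemma \ref{planes}(2), the alcoves $\mathbf a$ and $v\mathbf a$ lie at the two ends
of each strip $|q_i|<e$. So $e-1<|q_i|<e$ on $\mathbf a$. One of $|q_0|,|q_2|,|q_4|$ is
the sum of the other two, so $e>2(e-1)$, and $e=1$. Thus, if $\Pi$ is the span of the
$p_i$, the inversions of $v$ in $\Pi$ are the three positive roots among the $q_i$.

The six lines $\CC e_{p_i}$ lie in a single component $\cN_{v',w'}$ of $N^\Pi$. It is
singular at the origin, since $p_0\not\sim p_2$. Let $s$ be a left descent of $w'$. It
is a descent of $v'$, so its root is one of the $q_i$, say $q_0$. In the plane
$\langle q_0,\delta\rangle$ the simple roots are $q_0$ and $p_3=\delta-q_0$, and $v'$
corresponds to $s$. The trace of $X_{w'}$ on the flag variety of this plane contains
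$s_{p_3}s$, hence also $ss_{p_3}s$. So $N^{\langle q_0,\delta\rangle}$ contains the
singular surface $\cN_{s,\,ss_{p_3}s}$, contrary to $R=\emptyset$.
\end{proof}

The next lemma is an instance of the Campana--Peternell conjecture. A proof of that
conjecture has just been announced \cite{cp}, but we do not use it. We use two
published theorems.
\begin{itemize}
\item (Hwang--Mok \cite{hm}) If the structure group of a uniruled projective manifold
reduces to a proper connected reductive subgroup acting irreducibly, the manifold is
an irreducible Hermitian symmetric space.
\item (H\"oring \cite[Theorem 1.4]{ho}) If the tangent bundle of a rationally connected
projective manifold is a sum of two subbundles, one of them integrable, the manifold is
a product compatible with this splitting.
\end{itemize}

\begin{lemm}\label{homog}
Let $Z\subset\PP(V)$ be a smooth irreducible $T_0$-stable variety whose fixed points
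belong to $E$. Suppose that two of them are joined by a line of $Z$ exactly when they
are neighbours, and that these lines span the tangent spaces at the fixed points. Then
$Z$ is a product of minuscule varieties, and $\cO(1)$ is the product of their ample
generators.
\end{lemm}

\begin{proof}
We argue by induction on $\dim Z$. Having finitely many fixed points, $Z$ is rational,
hence simply connected. Statement (b) applies to $Z$, so its stable lines are free by
Lemma \ref{bad}. The non-free lines form a closed stable set, so all the lines of $Z$
are free. The universal family of lines $\cC\subset\PP(T_Z)$ is therefore smooth over
$Z$, and its connected components $\cC_i$ have connected fibres.

Consider the fibre $\cC_\beta$ over a fixed point, inside
$\PP(T_\beta Z)=\PP(\bigoplus\CC e_\gamma)$, the sum being over the neighbours of
$\beta$ in $Z$. Its fixed points are these $\gamma$. Its tangent space at $\gamma$ is
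$H^0(\ell,N_{\ell/Z}(-1))$, whose weights are the $\bar\rho-\bar\gamma$ for the common
neighbours $\rho$ of $\beta$ and $\gamma$ in $Z$. The stable curve with such a weight
is the line $\gamma\rho$, since no three roots are collinear. So each
$\cC_{i,\beta}$ satisfies the hypotheses of the lemma, and is a product of minuscule
varieties (possibly a point). For such a product, $h^0(\cO(1))$ is the number of fixed
points. Hence the injective map
$$T^*_\beta Z\longrightarrow\bigoplus_iH^0(\cC_{i,\beta},\cO(1))$$
is an isomorphism.

Flag varieties are rigid, so the families $\cC_i$ are locally trivial near the fixed
points, and this map remains an isomorphism nearby. Every orbit has a fixed point in
its closure, so the same holds everywhere. Thus $T_Z=\bigoplus\cD_i$, and
$\cC_i\subset\PP(\cD_i)$ is a locally trivial family of highest weight orbits of
irreducible representations.

Suppose that there are several $\cC_i$. On a line $\ell$ of $\cC_1$, the positive part
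of $T_Z|_\ell$ is the affine tangent space to the fibres of $\cC_1$, so it lies in
$\cD_1$. Therefore $T_Z/\cD_1$ is trivial on $\ell$, while $T_\ell\otimes\cD_1$ is
ample. So the Frobenius tensor $\wedge^2\cD_1\to T_Z/\cD_1$ vanishes on
$T_\ell\wedge\cD_1$. The directions $T_\ell$ span $\cD_1$, so $\cD_1$ is integrable. By
H\"oring's theorem $Z$ is a product, and we apply induction to its two fibres through
a fixed point.

Suppose that $\cC$ is connected. If $\cC=\PP(T_Z)$, then $Z$ is linear. Otherwise $\cC$
defines a structure to which the theorem of Hwang and Mok applies. So $Z$ is an
irreducible Hermitian symmetric space, and $\cO(1)$ is the ample generator, since $Z$
contains lines. Odd quadrics and Lagrangian Grassmannians contain conics stable under a
maximal torus, whereas the stable curves of $Z$ are lines. The remaining spaces are
minuscule.
\end{proof}

So $Y$ is the closed orbit in $\PP(V_\lambda)$ of a semisimple simply-laced group $L$,
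with $\lambda$ minuscule on each simple factor. It remains to bound
$(\lambda,\lambda)$. As $\dim V_\lambda=|E|$, the weights of $T_0$ on
$V_\lambda=H^0(Y,\cO(1))^*$ are the $\bar\beta$, $\beta\in E$, each with multiplicity
one. The torus $T_0$ acts on $V_\lambda$ through a maximal torus of $\CC^*\cdot L$.
Restriction of characters is then a linear map $\pi$ sending the pairs $(\nu,1)$, for
$\nu$ in the Weyl orbit of $\lambda$, to distinct roots of $G$.

Let $q$ be the average of the quadratic form $|\pi(\cdot)|^2$ over the Weyl group of
$L$. It is nonnegative and invariant, and $q(\lambda,1)=2$. Every root of $L$ is a
difference of two weights $\nu$, so $q\ge2$ on the roots of $L$. On each simple factor,
$q$ is therefore at least the standard form. These factors and the centre are mutually
orthogonal for $q$, so $(\lambda,\lambda)\le2$. This is case (4).

\medskip\noindent{\em Second case}: $R\ne\emptyset$.
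Here only finite parts matter, so we identify $E$ with its image in $\Phi$, and
$\delta$ with $0$. For $\beta\in R$, statement (a) and Lemma \ref{klein} give
$$A(\beta)=E_\beta\cup\{0\},\qquad E_\beta=\{\gamma\in E,\ (\gamma,\beta)=1\},\qquad
E_{-\beta}=E_\beta-\beta.$$
The normal weights of the conic are the $\gamma-\beta$ at $\beta$, and the $\gamma$ at
$-\beta$, for $\gamma\in E_\beta$. They are distinct modulo $\beta$, so its normal
bundle is $\cO_{\PP^1}(1)^{n-1}$. Hence two general points of $Y$ lie on a conic.

By a theorem of Ionescu and Russo \cite[Theorem 2.2]{ir}, a smooth variety with this
property, embedded by its complete linear system, either has Picard group $\ZZ\cO(1)$,
or is one of the following: a Segre product $\PP^a\times\PP^b$; a smooth hyperplane
section of one, that is, a Milnor hypersurface; or the blow-up of $\PP^n$ along
$\PP^s$, $-1\le s\le n-2$, embedded by the quadrics containing $\PP^s$.

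The $T_0$-stable curves of $Y$ are finite in number, so they are the curves stable under
a maximal torus of ${\rm Aut}(Y)$. A Segre product has no such conic. The blow-up has a
fixed point lying on $n-s-1$ of them, so $s=n-2$, and then $Y=H_{1,n}$. We are thus in
case (2), unless ${\rm Pic}(Y)=\ZZ\cO(1)$, which we now assume. The conic has
anticanonical degree $n+1$, so every line has anticanonical degree $(n+1)/2$.

\begin{lemm}
We have $R=E$.
\end{lemm}

\begin{proof}
Otherwise some $\beta\in R$ has a neighbour $\gamma\notin R$. Apply (b) to the line
$\ell$ joining them. The partner of $0$ must be $\gamma-\beta$. So all the $k_\rho$ are
at most one, and $\beta-\gamma$, if it belongs to $E$, is its own partner. In view of
(a), we get:
\begin{itemize}
\item[$(*)$] if $\rho\in E_\beta\setminus\{\gamma\}$ and $\rho\not\sim\gamma$, then
$(\rho,\gamma)=0$ and $\rho+\gamma-\beta\in E$.
\end{itemize}
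This holds for every $\gamma\in E_\beta\setminus R$. Moreover $-K_Y\cdot\ell=2+c$,
where $c$ is the number of neighbours of $\gamma$ in $E_\beta$. Since $|E_\beta|=n-1$,
we must have $c=|E_\beta|/2-1$. To contradict this, it suffices to show that $\gamma$
is a neighbour of at least half of $E_\beta\cap R$, and of all the other elements of
$E_\beta\setminus R$.

Let $\rho\in E_\beta\cap R$ with $\rho\not\sim\gamma$. By Lemma \ref{klein} for $\rho$,
the root $\rho'=\beta-\rho$ lies in $E_\beta$. By $(*)$ we have $(\rho',\gamma)=1$, so
$\rho'\sim\gamma$. If $\rho'$ were not in $R$, then $(*)$ for $\rho'$ would give
$\rho\sim\rho'$, since $(\rho,\rho')=-1$; this contradicts Lemma \ref{klein}. So
$\rho'\in R$, which proves the first point.

Now let $\gamma'\in E_\beta\setminus R$, with $\gamma'\ne\gamma$ and
$\gamma'\not\sim\gamma$. Then $\sigma=\gamma+\gamma'-\beta\in E$, and
$\beta,\gamma,\gamma'$ span a root system $A_3$. Let $Y'$ be the component through
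$\beta$ of the fixed locus of the subtorus on which these roots vanish. It is smooth
and contains $\sigma$. By (a), $\sigma$ has the four neighbours
$\gamma,\gamma',\gamma-\beta,\gamma'-\beta$, so $\dim Y'\ge4$. Hence $\beta$ has a
third neighbour $\tau$ in $Y'$. It is $\beta-\gamma$ or $\beta-\gamma'$, and by (a) and
$(*)$ it is a neighbour of both $\gamma$ and $\gamma'$.

In the chart at $\beta$, the only monomial on $Y'$ with the weight of $F_\sigma$ is
$y_\gamma y_{\gamma'}$. So on $Y'$ we have
$x_\beta x_\sigma=\kappa\,x_\gamma x_{\gamma'}$ with $\kappa\ne0$. This is impossible,
because $x_\beta,x_\gamma,x_{\gamma'}$ give three of the local coordinates of $Y'$ at
$\tau$.
\end{proof}

In particular, all the weights of $T_0$ on the tangent spaces of $Y$ at fixed points
are roots. For $p\in E$, let $\theta_p$ be the vector field $\partial/\partial y_0$ on
the chart at $p$. It has weight $-p$, and we claim that it is regular on $Y$.

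Use the action of $\CC^*$ given by the cocharacter $-p$, for which the chart is the open
Bia\l ynicki-Birula cell. Then $\theta_p$ has degree $2$, and all the tangent weights
have degree at most $2$. A polar divisor $D$ of $\theta_p$ is the closure of the cell
attracted by a fixed component $Z_D$, along which exactly one tangent weight is
negative. Choose $D$ so that the weight $h$ is minimal on $Z_D$. Then no other polar
divisor meets $Z_D$. Near a $T_0$-fixed point of $Z_D$, linearize the action, with
$D=\{u=0\}$ and other coordinates $z_j$. The functions $z_j$ have degree $\le0$, the
function $u^{-1}$ has degree $\le-1$, and the coordinate vector fields have degree
$\le2$. So every polar term has degree at most $1$, a contradiction.

These vector fields span $T_\beta Y$ for every $\beta\in E$. The weight $-\beta$ is
given by $\theta_\beta$. For $\gamma\in E_\beta$, put $p=\beta-\gamma\in E$. Then
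$p\sim\beta$, and for weight reasons the value of $\theta_p$ at the point
$[e_p+ye_\beta]$ is represented, up to a constant factor, by
$\eta_p+\kappa ye_\gamma$. If $\kappa=0$, the embedded tangent space of $Y$ at $\beta$
would contain $\eta_p$, whereas its part of weight zero is $\CC\eta_\beta$. So
$\kappa\ne0$, and $\theta_p(\beta)$ is a nonzero vector of weight $\gamma-\beta$.

Thus every fixed point lies in an open orbit of ${\rm Aut}(Y)$, and $Y$ is homogeneous.
It is the closed orbit of a simple group $L$ in $\PP(V_\lambda)$, with $\lambda$
fundamental. The stable curves through the base point correspond to the roots $\nu$ of
$L$ with $\langle\lambda,\nu^\vee\rangle>0$, and this number is their degree. One root
$\alpha$ gives the conic and the others give lines, so $\alpha^\vee$ is the highest
coroot. The normal bundle of the conic shows that $\langle\nu,\alpha^\vee\rangle=1$ for
the other $\nu$. If there were two root lengths, $\alpha$ would be short, and this
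would fail for the highest root. So $L$ is simply-laced and $\alpha$ is its highest
root. The simple root dual to $\lambda$ has product $1$ with $\alpha$, and coefficient
$2$ in $\alpha$. Hence $L$ has type D or E and $\lambda=\alpha$. So $Y$ is the adjoint
variety, whose cone is the minimal orbit closure of case (3).

\medskip\noindent{\em End of the proof}.
We must show that $N$ is the cone over $Y$. The conormal bundle of $Y$ in $\widetilde N$
is the ample bundle $\cO(1)$. By Grauert's theorem \cite[\S4, Satz 7]{gr}, a
neighbourhood of $Y$ is isomorphic to a neighbourhood of the zero section of its normal
bundle, provided that
$$H^1(Y,\cO(k))=H^1(Y,T_Y(k))=0\qquad{\rm for\ all\ }k\ge1.$$
The first group vanishes because $Y$ is Fano. In case (4) the second one vanishes by
Bott's theorem, since $T_Y$ is a sum of irreducible bundles with dominant highest
weights. In case (3), $T_Y$ is an extension of $\cO(1)$ by the contact distribution,
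which is irreducible with highest weight $\alpha-\alpha_i$, where $\alpha_i$ is the
simple root not orthogonal to $\alpha$. As $(k+1)\alpha-\alpha_i$ is dominant, Bott's
theorem applies again. In case (2), with $P=\PP^a\times\PP^b$, use the sequence
$$0\longrightarrow T_Y(k)\longrightarrow T_P(k)|_Y\longrightarrow\cO_Y(k+1)
\longrightarrow0.$$
The middle term has no $H^1$, since $H^1(T_P(k))=H^2(T_P(k-1))=0$. The last map is onto
on sections, since $x_0,\ldots,x_a$ are partial derivatives of the equation of $Y$.

Both $N$ and the cone $C$ over $Y$, in its complete embedding, are normal. Contracting
$Y$, we see that their germs at the origin are isomorphic. So the completed local ring
of $N$ has a derivation that preserves the maximal ideal $\fm$ and is the identity on
$\fm/\fm^2$. This ring is the product of the finite-dimensional $T$-weight spaces of
$\cO(N)$. The component of weight zero of the derivation is therefore a derivation of
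$\cO(N)$ with the same properties. It acts by $k$ on $\fm^k/\fm^{k+1}$, so it is
diagonalizable, and its eigenspaces split the $\fm$-adic filtration. Hence
$\cO(N)\simeq{\rm gr}_\fm\cO(N)\simeq\cO(C)$. Since $N$ is singular, $Y$ is not linear.
Translating by $\cB$, we obtain the first assertion of the theorem.

For the converse, case (1) occurs for $SL_2$, as we saw in Lemma \ref{planes}. For the
others we use a construction in the spirit of \cite{bp}. Let $s$ be a node of a finite
or affine diagram of type ADE, with at least three nodes. Let $L$ be the Levi subgroup
given by the other nodes, and $\lambda$ the sum of its fundamental weights at the nodes
adjacent to $s$. In the partial flag variety embedded by the fundamental weight of $s$,
the curve $X_s$ is a line. It joins the base point, which is fixed by $L$, to the
highest weight line of an $L$-module $V_\lambda$. So if $Y$ is the Schubert variety
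indexed by a minimal coset representative $g$ in the closed orbit of $\PP(V_\lambda)$,
then $X_{gs}$ is the projective cone over $Y$. If $Y$ is smooth and not linear, the
vertex is its only singular point. Pulling back to $\cF$, we obtain the cone over $Y$
as a generic singularity.

Taking for $s$ the affine node gives the adjoint varieties. In type $A_b$ it also gives
their Schubert subvarieties $H_{a,b}$, $a\le b$. Finally, given $(L,\lambda)$ as in case
(4), join a new node to the nodes of $L$ marked by $\lambda$. The resulting diagram is
connected, and its quadratic form is nonnegative because $(\lambda,\lambda)\le2$. So it
is finite or affine of type ADE, and the construction applies. This proves the theorem.

\medskip\noindent{\em Indefinite type}.
Consider the Kac--Moody group whose $3\times3$ Cartan matrix has all its off-diagonal
entries equal to $-2$. Its Weyl group is the free product of three involutions $a,b,c$.
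Let $v=(abc)^j$ and $w=(abc)^{j+1}$, with $j\ge1$.

If $v<u\le w$, a subword of $w$ with product $u$ is reduced, by parity. Its $i$-th
letter sits in position $i$, $i+1$ or $i+2$, and these positions carry distinct letters,
so the subword is unique. The fibre of the Bott--Samelson resolution over $u$ thus has a
single $T$-fixed point, so it is a point, and $X_w$ is smooth at $u$. On the other hand,
erasing any one letter of $w$ gives a reduced word lying above $v$. The interval $[v,w]$
has length three and $3j+3$ coatoms, so $P_{v,w}(q)=1+3jq$ by the standard formula for
such intervals (see \cite{bb}). The threefolds $\cN_{v,w}$, $j\ge1$, are therefore
pairwise non-isomorphic generic singularities.

\end{document}
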